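\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\p}{\mathfrak p}\newcommand{\f}{\mathfrak f}\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}\newcommand{\cB}{\mathcal B}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cV}{\mathcal V}\newcommand{\cA}{\mathcal A}
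\newcommand{\cH}{\mathcal H}\newcommand{\z}{\mathbf z}\newcommand{\bR}{\mathbf R}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\lk}{lk}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Nm}{Nm}
\newcommand{\cl}{\mathrm{cl}}

\title{On the $p$-adic interpolation of Hecke $L$-values across CM types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field containing a CM field. The $p$-adic $L$-functions of $K$ are constructed for one CM type at a time, and at a non-ordinary prime each lives on the character variety of its own type. We prove that, for every prime $p$, a single integral form on local Iwasawa cohomology interpolates the critical Hecke $L$-values of all CM types. This gives congruences between $L$-values of different CM types.
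\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L/\Q_p$ be a finite extension. The character variety of Schneider and Teitelbaum \cite{ST} is a curve in the polydisc of all continuous characters of $o_L$. Colovi\'c \cite{Col} has shown that a function on this curve which is defined over $L$ and bounded by $1$ lies in $o_L[[o_L]]$. This settles a question of Ardakov and Berger \cite{AB}; for quadratic $L$ see also \cite{BSS}. Such a function therefore spreads over the whole polydisc, and acquires values on the character varieties of the other embeddings of $L$.

We establish a phenomenon of the same kind for $p$-adic $L$-functions, which were the first application of the character variety. Let $K$ be a number field of degree $2g$ containing a CM field. A CM type of $K$ will always mean one lifted from a CM subfield. For a $p$-ordinary CM type $\Sigma$, the critical Hecke $L$-values of type $\Sigma$ are interpolated by a measure \cite{Katz,KS1}. For arbitrary $\Sigma$ and unramified $p$, Kings and Sprang \cite{KS2} construct a $p$-adic $L$-function on a character variety that depends on $\Sigma$.

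The conjectures of Kato \cite{Kato1} and Perrin-Riou \cite{PR} predict more. There should be one integral element, in an exterior power of Iwasawa cohomology, which sees every CM type. For $g=1$ it is given by elliptic units \cite[\S15]{Kato2}. For $g>1$ no substitute for elliptic units is known in general. We construct the predicted element in local cohomology.

Put $C=\CC_p$, with integers $o$ and maximal ideal $\mathfrak m$, and embed $\Qb$ in $\CC$ and in $C$. Let $\f\subset o_K$ be a nonzero ideal prime to $p$ such that $1$ is the only root of unity congruent to $1$ modulo $\f$. Let $\fc\subset o_K$ be prime to $p\f$. Put $\cG=\operatorname{Gal}(K(\f p^\infty)/K)$ and $\Lambda=\Z_p[[\cG]]$. A profinite $\Lambda$-algebra $M$ is a Galois module through $\cG$, and we write $H(M)=\bigoplus_{\p\mid p}H^1(K_\p,M)$.

\begin{definition}
An \emph{Iwasawa form} is a family of skew-symmetric $M$-multilinear maps
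\[
\z_M:H(M)^g\longrightarrow o\otimes_{\Z_p}M,
\]
functorial in the commutative discrete $\Lambda$-algebra $M$ of finite cardinality.
\end{definition}

In the limit, an Iwasawa form gives a $\Lambda$-linear map $\bigwedge^g_\Lambda H(\Lambda)\to o[[\cG]]$. For a character $\chi:\cG\to o_E^\times$, with $E\subset C$ finite over $\Q_p$, it likewise gives an alternating $C$-valued form $\z_\chi$ on $H(o_E(\chi))\otimes_{o_E}C$.

Let $J=\operatorname{Hom}(K,\Qb)$. An algebraic Hecke character $\chi$ of conductor dividing $\f p^\infty$ has infinity type $w\in\Z^J$ if $\chi((\lambda))=\lambda^w=\prod_\tau\tau(\lambda)^{w_\tau}$ whenever $\lambda\equiv1$ modulo the conductor. It is \emph{critical of type $\Sigma$} if $\Sigma=\{\tau:w_\tau<0\}$ is a CM type. Write $L_{\mathfrak n}(\chi,s)=\sum\chi(\fa)\Nm\fa^{-s}$, summed over ideals prime to $\mathfrak n$. Lubin--Tate periods give a basis $(e_\sigma)_{\sigma\in\Sigma}$ of the tangent space $\bigoplus_\p D_{\rm dR}(\chi_\p)/\mathrm{Fil}^0$ over $C$, see Section \ref{classes}. Let $\exp$ be the Bloch--Kato exponential \cite{BK}.

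\begin{theorem}\label{main}
For every prime $p$ there is an Iwasawa form $\z$ with the following property. For every CM type $\Sigma$ and every critical $\chi$ of type $\Sigma$, infinity type $w$ and conductor dividing $\f p^\infty$,
\[
\z_\chi\Big(\bigwedge_{\sigma\in\Sigma}\exp(e_\sigma)\Big)
=\pm\,\chi(u_\Sigma)\,\Omega_{p,\Sigma}^{-w}\cdot\big(\Nm\fc-\chi(\fc)^{-1}\big)\,\Omega_\Sigma^{w}\,L_{p\f}(\chi,0).
\]
Here $\Omega_\Sigma\in(\CC^\times)^J$ and $\Omega_{p,\Sigma}\in(C^\times)^J$ are periods of an abelian variety of type $\Sigma$, and $u_\Sigma\in\cG$. These and the sign do not depend on $\chi$. The product to the right of the dot is an algebraic number.
\end{theorem}

The point is that $\z$ is chosen before $\Sigma$. Let $J_\p\subset J$ be the embeddings inducing $\p$, and call $(|\Sigma\cap J_\p|)_\p$ the \emph{signature} of $\Sigma$. Types of equal signature are read off from the same summand of the exterior power, so the theorem ties their $L$-values together. If $K$ is a CM field and no prime above $p$ splits in $K/K^+$, where $K^+$ is the real subfield, then all $2^g$ types have the same signature.

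Here is a concrete case, which applies to a positive proportion of primes for every CM field. It compares the central values attached to CM abelian varieties of type $\Sigma$ with values of any other type. Normalize the periods using bases of de Rham cohomology and of homology over $o_K$ that are integral bases at $p$, and put
$\mathcal L(\chi)=(\Nm\fc-\chi(\fc)^{-1})\,\Omega_\Sigma^wL_\f(\chi,0)$.

\begin{corollary}\label{kummer}
Let $K$ be a CM field. Suppose that $p$ splits completely in $K^+$ and that all primes above $p$ are inert in $K/K^+$. Let $\Sigma,\Sigma'$ be any two CM types. Let $\chi,\chi'$ have conductor dividing $\f$ and infinity types $w,w'$ given, for $\sigma\in\Sigma$, by
\[
(w_\sigma,w_{\bar\sigma})=(-1,0),\qquad
(w'_\sigma,w'_{\bar\sigma})=\begin{cases}(-p-1,1)&\sigma\in\Sigma',\\(0,-p)&\sigma\notin\Sigma'.\end{cases}
\]
Thus $\chi$ has type $\Sigma$ and $\chi'$ has type $\Sigma'$. If $\chi\equiv\chi'\bmod\mathfrak m$, then $\mathcal L(\chi)$ and $p^{|\Sigma\cap\Sigma'|}\mathcal L(\chi')$ lie in $o$, and one is a unit if and only if the other is.
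\end{corollary}

Since $\lambda^w\equiv\lambda^{w'}\bmod\mathfrak m$ for $\lambda$ prime to $p$, such a $\chi'$ exists for every $\chi$ and $\Sigma'$ once $\f$ is enlarged.

We define $\z$ in characteristic $p$, where abelian varieties of equal signature become isogenous. Several ingredients come from earlier work. Kings and Sprang \cite{KS1} obtain Hecke $L$-values from unit-equivariant coherent cohomology of an abelian variety, following the topological polylogarithm of \cite{BKL}; Section \ref{EK} is a dual version of their computation. Nekov\'a\v r and Scholl \cite{NS} proposed that such classes should give elements of exterior powers of Galois cohomology. Symmetric powers of $\Div^1$ are used by Fargues \cite{Far} for local class field theory and by Li-Huerta \cite{LH} for the local plectic conjecture. Capping local cocycles with a fundamental class of $p$-units is a device of Spie\ss\ \cite{Sp}, also used in \cite{FG}.

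\begin{remark}
We do not prove that $\z$ comes from global cohomology, as the conjectures predict, or that it is determined by Theorem \ref{main}. The theorem of \cite{Col} motivates the question but is not used in the proof.
\end{remark}

\subsection{Structure of the paper}
In Section \ref{back} we set up the local objects and outline the argument. In Section \ref{proof} we construct $\z$ and deduce Theorem \ref{main} and Corollary \ref{kummer} from two propositions. The first, a local reciprocity law, is proved in Section \ref{rec}. The second, an evaluation by Eisenstein--Kronecker series, is proved in Section \ref{EK}.

\section{Notation and background}\label{back}

Let $k=o/\mathfrak m$ and $W=W(k)\subset o$. Cohomology of $L^\times$ and of subgroups of $K^\times$ is that of abstract groups. A sign $\pm$ depends only on orderings and orientations. If a section $f$ is defined away from a closed subset, $\partial f$ is its class in $H^1$ with support in that subset.

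\subsection{Hecke characters}
Put $K_p=K\otimes\Q_p$ and $o_p=o_K\otimes\Z_p$. Let $[\fa]\in\cG$ be the geometric Frobenius of $\fa$. We view $\chi$ as a character of $\cG$ by $\chi([\fa])=\chi(\fa)$. Let $\kappa:K_p^\times\to\cG$ be the Artin map with the arithmetic normalization. If $\fa^{(p)}$ denotes the prime-to-$p$ part of $\fa$, then
\begin{equation}\label{artin}
\kappa(\lambda)=[(\lambda)^{(p)}]\quad\text{for }\lambda\in K^\times,\ \lambda\equiv1\bmod\f,
\qquad\qquad \chi(\kappa(a))=\phi(a)\,a^w,
\end{equation}
where $\phi:K_p^\times\to\Qb^\times$ is a locally constant character.

\subsection{Universal covers and divisors}\label{facts}
Let $L/\Q_p$ be finite and $1\le r\le[L:\Q_p]$. For a perfectoid space $S$ over $k$, let $X_S$ be the Fargues--Fontaine curve over $\Q_p$, and put $B_r(S)=H^0(X_S\otimes L,\cO(r))$. We use the following facts.

(a) Let $G$ be a formal $p$-divisible group over $k$ of height $[L:\Q_p]$ and dimension $r$, with an action of $o_L$. Its universal cover $\varprojlim_pG$ is $L$-linearly isomorphic to $B_r$. Coordinates on $G$ give $B_r=\Spd R$ with $R=k[[T_1^{1/p^\infty},\dots,T_r^{1/p^\infty}]]$. See \cite[Theorem A, Proposition 3.1.3]{SW} and \cite[\S II.2]{FS}.

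(b) Put $\Div^r=(B_r-0)/\underline{L^\times}$. Multiplication of sections induces $m:(\Div^1)^r\to\Div^r$, and $\Div^r$ is the quotient of $(\Div^1)^r$ by the symmetric group $S_r$ as a v-sheaf. See \cite{Far} and \cite[Proposition II.3.6]{FS}.

(c) We have $\Div^1=(\Spd L/\varphi^\Z)\times\Spd k$, and $B_1-0\to\Div^1$ is the Lubin--Tate torsor \cite{Far}. Let $M$ be a module-finite $\Z_p$-algebra with a continuous character $\chi:G_L\to M^\times$, viewed on $L^\times$ by the Artin map. Let $M_r$ be the sheaf on $\Div^r$ of continuous $M$-valued functions with $f(ax)=\chi(a)f(x)$. Then $M_1$ is the sheaf attached to the Galois module $M$, and $m^*M_r=M_1^{\boxtimes r}$. Accordingly, on a module of functions twisted by $\chi$, an element $a\in L^\times$ acts by $\chi(a)^{-1}a^*$.

(d) An embedding $\tau:L\to C$ and an untilt over $C$ give a point $\infty_\tau$ of $X_S\otimes L$. The fiber of $\cO(1)$ there is a constant line, which we trivialize once and for all. Evaluation gives additive functions $\log_\tau$ on $B_{r,C}$ with
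\[
\log_\tau(ax)=\tau(a)\log_\tau(x),\qquad \log_\tau(x_1\cdots x_r)=\prod_i\log_\tau(x_i)\quad(x_i\in B_{1,C}).
\]
Suppose that $G$ is lifted to $o$, up to isogeny and with its $o_L$-action. The universal cover maps to the universal vector extension of the lift. The $\tau$-component of the logarithm of this extension is a nonzero multiple of $\log_\tau$ \cite[Lemma 3.5.1]{SW}.

Choose $0\ne t_\tau\in B_1(C)$ with $\log_\tau(t_\tau)=0$. For a set $I$ of $r$ embeddings put $t_I=\prod_{\tau\in I}t_\tau$. A nonzero section of $\cO(r)$ has $r$ zeros, so the common zero locus of the $\log_\tau$, $\tau\in I$, is $Lt_I$. Let $\infty_I\in\Div^r_C$ be the closed point given by $t_I$.

\subsection{Polar parts}\label{polar}
Let $\bR=W(R)\widehat\otimes_Wo$. Writing $T_i$ for the Teichm\"uller lifts, $\bR$ is the $(p,T)$-adic completion of $o[T^{1/p^\infty}]$, and $\Spd\bR=B_r\times\Spd o$. In $\Spa\bR$ consider the $L^\times$-stable open subsets
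\[
\cY=\{(T_1,\dots,T_r)\ne0\},\qquad\cB=\{p\ne0\},\qquad\cP=\cY\cup\cB,\qquad\cX=\cY\cap\cB.
\]
Thus $\cY=(B_r-0)\times\Spd o$ and $\cB=B_{r,C}$. Put
\[
N=\varprojlim_nH^r_{(T)}(\bR/p^n).
\]
This is the $p$-adic completion of the free $o$-module on the monomials $T^a$ with all $a_i\in\Z[1/p]_{<0}$.

\begin{lemma}\label{cech}
The space $\cP$ is perfectoid, $H^i(\cP,\cO)=0$ for $i>r$, and the natural map
\[
N[1/p]/N=H^{r+1}_{(p,T)}(\bR)\longrightarrow H^r(\cP,\cO)
\]
is bijective.
\end{lemma}

\begin{proof}
Put $T_0=p$ and cover $\cP$ by the $r+1$ rational subsets $U_i=\{|T_j|\le|T_i|\ne0\text{ for all }j\}$. The ring of functions on $\bigcap_{i\in I}U_i$ is the completion of $o[T^{1/p^\infty}][T_i^{-1}:i\in I]$ for the valuation giving $cT^a$ the value $v_p(c)+\sum a_j$. It is perfectoid, with pseudo-uniformizer $T_i^{1/p}$ for $i\in I$. Hence the \v Cech complex computes the cohomology.

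This complex is a completed direct sum over $a\in\Z[1/p]^r$. If $a_j\ge0$ for some $j\geq1$, inserting the index $j$ contracts the $a$-part in positive degrees without lowering valuations. If all $a_j<0$, the $a$-part is $o\to C$ in degrees $r-1$ and $r$. In a convergent series in these monomials almost all coefficients lie in $o$. So $H^r=\bigoplus_{a<0}(C/o)T^a$, as claimed.
\end{proof}

Let $Z\subset\cB$ be closed in $\cP$, and let $\xi\in H^r_Z(\cB,\cO)$. There is a unique $x\in N[1/p]$ such that $p^{-n}x$ and $p^{-n}\xi$ have the same image in $N[1/p]/N$ for all $n$. We call $x$ the \emph{polar part} of $\xi$.

Suppose that $(p,y_1,\dots,y_r)$ is an ideal of definition of $\bR$ and $f\in\bR$. The fraction $f/(y_1\cdots y_r)$ defines a class supported on $y=0$. Its polar part is, up to sign, the element of $N$ given by the same fraction: after division by $p^n$, both become $f/(p^ny_1\cdots y_r)$ in $H^{r+1}_{(p,T)}(\bR)$.

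\subsection{The classes $e_\sigma$ and $\delta$}\label{classes}
Let $E\subset C$ be finite over $\Q_p$ and contain all conjugates of $L$. Let $\chi:G_L\to o_E^\times$ satisfy $\chi(a)=\phi(a)a^w$ on $L^\times$, with $\phi$ locally constant. Suppose that $\Sigma=\{\tau:w_\tau<0\}=\{\sigma_1,\dots,\sigma_r\}$. Let $\cV_r$ be the sheaf on $\Div^r_C$ of functions on $\cX$ with $f(ax)=\chi(a)f(x)$.

The function $at_I\mapsto\phi(a)$ extends to a locally constant function $\phi_I$ near $L^\times t_I$, with $\phi_I(ax)=\phi(a)\phi_I(x)$. Indeed, the polydiscs $Q=\{|T_i|\le|p|^n\}$ are open $o_L$-submodules of $\cB$. If $a\in o_L$ and $a(t_I+Q)$ meets $t_I+Q$, then $(a-1)t_I\in Q$, which forces $\phi(a)=1$ for large $n$. So we may put $\phi_I=\phi(a)$ on $a(t_I+Q)$.

For $\sigma\in\Sigma$ consider the section
\[
f_\sigma=\phi_{\{\sigma\}}\prod_\tau\log_\tau^{w_\tau}
\]
of $\cV_1$ on a punctured neighborhood of $\infty_\sigma$. Let $X$ be the Fargues--Fontaine curve of the tilt of $\widehat{\overline L}$, with its point $\infty$. By (c), $\Div^1_C=[X_C/G_L]$. By (d), $\log_\sigma$ is a local equation for the part of the divisor $\infty\times\Spa C$ lying over $\sigma$. Hence the principal part of $f_\sigma$ is a nonzero element
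\[
e_\sigma\in\big(B_{\rm dR}/B_{\rm dR}^+\otimes E(\chi)\big)^{G_L}\otimes_EC=\big(D_{\rm dR}(\chi)/\mathrm{Fil}^0\big)\otimes_EC.
\]
Here we bound the pole order and use an orthonormal $E$-basis of $C$ to take invariants; the equality is \cite[Lemma 3.8.1]{BK}. The element $e_\sigma$ spans the line on which $L$ acts by $\sigma$. This is the basis used in Theorem \ref{main}.

On $\Div^r_C$ we define, by excision,
\[
\cl=\phi_\Sigma\prod_{\tau\notin\Sigma}\log_\tau^{w_\tau}\cdot\,\partial\big(\log_{\sigma_1}^{w_{\sigma_1}}\big)\cup\dots\cup\partial\big(\log_{\sigma_r}^{w_{\sigma_r}}\big)\ \in\ H^r_{\infty_\Sigma}(\Div^r_C,\cV_r).
\]
On perfectoid spaces the v-cohomology and analytic cohomology of $\cO$ agree \cite[Proposition 8.8]{Sch}. So $\cl$ pulls back to an equivariant class on $\cX$ supported on $L^\times t_\Sigma$. Multiply it by a finitely supported function on $L^\times/o_L^\times=\Z$. The support is then a profinite set of $C$-points, which is closed in $\cP$. Taking polar parts gives an $L^\times$-equivariant map
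\[
\delta:\Z[L^\times/o_L^\times]\longrightarrow N[1/p](\chi).
\]
Finally, let $\mathbf b\in H^1(L^\times,\Z[L^\times/o_L^\times])$ be inflated from a generator of $H^1(\Z,\Z[\Z])\cong\Z$.

\subsection{Sketch of the proof}
Let $A_0/k$ be the reduction of an abelian variety of type $\Sigma$. The perfect scheme $\widetilde A=\varprojlim_pA_0$ has no higher coherent cohomology. So a polar part at the origin extends to an equivariant class on the complement, uniquely up to constants, and this class can be evaluated on a degree zero divisor of torsion points. We call the result a linking number.

On the other hand, $r$ Galois cohomology classes of $L$ give a class on $\Div^r$ by (b), and hence a cocycle of polar parts. The form $\z$ is the linking number of the product of these cocycles. Only the signature of $\Sigma$ has been used so far.

For Bloch--Kato exponentials the cocycle is $\delta_*\mathbf b$, because the logarithms in (d) are multiplicative. Only now do we choose a lift $A$ of type $\Sigma$. The polar part $\delta$ is pulled back from the universal vector extension of $A$. In characteristic zero this extension also has no higher coherent cohomology, so the linking number is algebraic and can be computed over $\CC$.

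\section{Proof of Theorem \ref{main}}\label{proof}

The local input is the following reciprocity law, proved in Section \ref{rec}.

\begin{proposition}\label{local}
For $\Z_p$-algebras $M$ of finite cardinality with a character $G_L\to M^\times$, there are skew-symmetric $M$-multilinear maps
\[
\rho_M:H^1(L,M)^r\longrightarrow H^1(L^\times,N\otimes M),
\]
functorial in $M$, with the following property. Let $\chi$ be as in Section \ref{classes}. Suppose that $c_i\in H^1(L,o_E(\chi))$ equals $a_i\exp(e_{\sigma_i})$ over $C$, and that $a\delta$ takes values in $N$, where $a=\prod a_i$. Then for all $n$ the image of $\rho_{o_E/p^n}(c_1,\dots,c_r)$ in $H^1(L^\times,N/p^n(\chi))$ is $\pm(a\delta)_*\mathbf b$.
\end{proposition}

\subsection{Construction of the form}
Fix a signature $(r_\p)$ and let $P=\{\p:r_\p>0\}$. Let $A_0/k$ be the reduction of one abelian variety with CM by $o_K$ and with this signature. Fix $x\in A_0(k)$ with annihilator $\f$.

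For $\p\in P$ the group $A_0[\p^\infty]$ is formal of dimension $r_\p$. Identify its universal cover with $B_{r_\p}$ for $L=K_\p$, and let $N_\p$ be the module of Section \ref{polar}. For $\p\notin P$ the group is \'etale. Fix a basis $t_\p$ of its Tate module $T_\p$, and let $N_\p$ be the continuous functions $T_\p\to o$. Put $N_p=\widehat\bigotimes_\p N_\p$.

Let $\Gamma$ be the group of $P$-units congruent to $1$ modulo $\f$, and $\Gamma_0=\Gamma\cap o_K^\times$. These are free abelian of ranks $g-1+|P|$ and $g-1$. Fix fundamental classes $[\Gamma]$ and $[\Gamma_0]$ in their top homology. The group $\Gamma$ acts on $\widetilde A=\varprojlim_pA_0$ and preserves the closed subset $Z_0$ above $0\in A_0$. Since $p$ is the product of Frobenius and Verschiebung, $\widetilde A$ is perfect.

For an $o$-algebra $S$ killed by a power of $p$, put $\cO_S=W\cO_{\widetilde A}\otimes_WS$.

\begin{lemma}\label{acyclic}
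We have $R\Gamma(\widetilde A,\cO_S)=S$ and $R\Gamma_{Z_0}(\widetilde A,\cO_S)=(N_p\otimes_oS)[-g]$.
\end{lemma}

\begin{proof}
Multiplication by $p$ acts as $p^i$ on $H^i(A_0,\cO)$, so $R\Gamma(\widetilde A,\cO)=k$. The first claim follows by d\'evissage and base change, since $W_n\cO$ is flat over $W_n$.

Cohomology with support in $A_0[p^j]$ is concentrated in degree $g$ and is unchanged by completion. The same then holds for $Z_0$. The completion of $\widetilde A$ along the fiber over $0$ is $\prod_{\p\notin P}T_\p\times\prod_{\p\in P}\varprojlim_pA_0[\p^\infty]$, which gives the second claim.
\end{proof}

Torsion points of $A_0$ of order prime to $p$ lift uniquely to torsion points of $\widetilde A$. Let $D$ be a $\Gamma$-invariant $S$-linear combination of nonzero such points, of degree zero. Evaluation gives a morphism $\ev_D:R\Gamma(\widetilde A-Z_0,\cO_S)\to S$ in the derived category of $S[\Gamma]$-modules, and it kills the constants. By Lemma \ref{acyclic} it factors through a class
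\[
\lk_D\in\operatorname{Ext}^{g-1}_{S[\Gamma]}(N_p\otimes_oS,\,S).
\]
The factorization is unique because $\operatorname{Hom}(S[1],S)=0$. In particular it is functorial in $S$ and compatible with restriction to $\Gamma_0$.

Let $\operatorname{Cl}$ be the ray class group modulo $\f$, divided by the classes of the primes in $P$. Let $\fa$ run over integral representatives of $\operatorname{Cl}$ prime to $p\f$. We use the $\Lambda$-valued divisor
\begin{equation}\label{divisor}
D=\sum_\fa[\fa]\,\Big(\Nm\fc\cdot 1_{x+A_0[\fa]}-1_{x+A_0[\fa\fc]}\Big).
\end{equation}

For $\p\notin P$ let $\epsilon_\p\in N_\p\otimes M$ be the function $at_\p\mapsto\kappa(a)$ for units $a$, extended by zero. It is invariant under the twisted action of the local units. For $\p\in P$ let $c_\p\in H^1(K_\p,M)^{r_\p}$. By \eqref{artin}, $\kappa$ is trivial on $\Gamma$, so the twists cancel in
\[
\rho(c)=\bigcup_{\p\in P}\rho_M(c_\p)\cup\bigotimes_{\p\notin P}\epsilon_\p\ \in\ H^{|P|}(\Gamma,N_p\otimes M).
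\]
Taking $S=o\otimes M$, we define
\[
\z_M(c)=\big\langle\lk_D\circ\rho(c),[\Gamma]\big\rangle.
\]
Do this once for each signature of a CM type. Put $\z_M=0$ on tuples of any other multidegree, and extend by multilinearity and skew-symmetry. This is an Iwasawa form.

\subsection{Lifts of a given type}\label{lifts}
Let $\Sigma$ be any CM type of signature $(r_\p)$. Let $A/\Qb$ have CM by $o_K$ and type $\Sigma$. It has a good model $\cA$ over a discrete valuation ring $o'\subset o$ finite over $W$.

Over a large finite field the Frobenius endomorphisms of $\cA_k$ and $A_0$ lie in $K$. By the Shimura--Taniyama formula they have the same absolute value at every place. So they agree after a further extension, and Tate's theorem gives a $K$-linear isogeny from $A_0$ to $\cA_k$; see \cite{Tate}. Tensoring $A$ with a fractional ideal, we obtain a quasi-isogeny which is an isomorphism on the Tate modules at all primes of $K$ outside $P$. It identifies $\widetilde A$ with $\varprojlim_p\cA_k$.

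Choose a uniformization $A(\CC)=\CC^\Sigma/\fl$ in which $x$ is the class of $1$ and $\fl=\f\fb^{-1}$, with $\fb$ integral and prime to $p\f$. It identifies $T_pA$ with $o_p$. Let $q:A^\natural\to A$ be the universal vector extension \cite{MM}, and $\cF=q_*\cO$. The invariant differentials on $A^\natural$ form $H^1_{\rm dR}(A)$. Choose an eigenbasis $(\omega_\tau)_{\tau\in J}$ and put $\Omega_{\Sigma,\tau}=\int_1\omega_\tau$, where $1\in K=H_1(A(\CC),\Q)$.

The scheme $\widetilde A_n=(\widetilde A,W_n\cO\otimes_Wo')$ is a nilpotent thickening of $\widetilde A$. For affine open $U\subset\widetilde A_n$, the map $\cA^\natural(U)\to\cA(U_{\rm red})$ is surjective, and its kernel is killed by a fixed power of $p$. It therefore becomes bijective on $\varprojlim_p$. The tautological point of $\widetilde A$ thus gives $o_K$-equivariant morphisms
\[
\pr_j:\widetilde A_n\longrightarrow\cA^\natural,\qquad p\pr_{j+1}=\pr_j,
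\]
compatible in $n$. They take torsion points to torsion sections.

Let $w$ be an infinity type of type $\Sigma$, and let $\Phi:o_p\to\Qb$ be constant modulo $p^j$. Each torsion point of $A$ has a unique torsion lift to $A^\natural$. On the completion of $A^\natural$ along the fiber over this point, let $\ell_\tau$ be the primitive of $\omega_\tau$ vanishing at the lift. The $\ell_\sigma$ with $\sigma\in\Sigma$ are formal parameters on $A$, and the other $\ell_\tau$ have degree one along the fibers. So there is a class
\[
\xi(\Phi)\in H^g_{A[p^j]}(A,\cF)\quad\text{with component }\ \Phi(y)\prod_\tau(p^j\ell_\tau)^{w_\tau}\ \text{ at }y/p^j.
\]
After enlarging $o'$, a multiple of it by a power of $p$ extends to $\cA$. Pulling back by $\pr_j$ for all $n$ defines $\delta_A(\Phi)\in N_p[1/p]$.

We compare this with Section \ref{classes}. Let $\chi$ be critical with infinity type $w$. Put
\[
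\mathcal U=\prod_{\p\in P}K_\p^\times\times\prod_{\p\notin P}o_{K_\p}^\times,\qquad
\delta=\bigotimes_{\p\in P}\delta_\p\otimes\bigotimes_{\p\notin P}\chi(\epsilon_\p):\ \Z[\mathcal U/o_p^\times]\to N_p[1/p].
\]
For $\p\in P$, the point $t_\p=t_{\Sigma\cap J_\p}$ spans the kernel of the logarithm of $\cA[\p^\infty]$ on its universal cover. This kernel is the rational Tate module. So $t=(t_\p)_\p$ is an element of $\mathcal U\subset V_pA$.

\begin{lemma}\label{compare}
There is $\gamma\in(C^\times)^J$, independent of $\chi$, with the following property. If $F\subset\mathcal U\cap o_p$ is a finite union of cosets of $o_p^\times$ and $\Phi(y)=\phi(-y)1_F(y)$, then
\[
\delta_A(\Phi)=\pm\,\phi(-t)\,\gamma^w\,\delta(1_{t^{-1}F}).
\]
\end{lemma}

\begin{proof}
Over $\cA[p^\infty]$, the extension $\cA^\natural$ is the product of the universal vector extensions of the $\cA[\p^\infty]$. For $\tau\in J_\p$, the function $\ell_\tau$ is the $\tau$-component of the logarithm of the $\p$-factor. We may take $F$ to be one coset. Then $\xi(\Phi)$ is a product, and we treat each $\p$ separately.

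Let $\p\in P$. By (d), $p^j\ell_\tau\circ\pr_j=\gamma_\tau\log_\tau$ on $\cB$, with $\gamma_\tau\ne0$. The $\ell_\sigma$, $\sigma\in\Sigma\cap J_\p$, are analytic parameters at each torsion point of the generic fiber of $\cA[\p^\infty]$. So the pullback of the $\p$-factor of $\xi(\Phi)$ to $\cB$ is the cup product defining $\cl$, multiplied by $\prod_{\tau\in J_\p}\gamma_\tau^{w_\tau}$, with $\phi_\Sigma$ replaced by the $\p$-factor of $\Phi$. At $y=at_\p$ we have $\phi(-y)=\phi(-t_\p)\phi_\Sigma(y)$. Now write the algebraic class as a fraction in integral coordinates of $\cA[\p^\infty]$. By the end of Section \ref{polar}, its polar part is the $\p$-factor of $\delta_A(\Phi)$, up to sign.

Let $\p\notin P$. The universal vector extension of $\Q_p/\Z_p$ is $(\mathbb G_a\oplus\Q_p)/\Z_p$. Hence $p^j\ell_\tau\circ\pr_j$ is the function $at_\p\mapsto\gamma_\tau\tau(a)$ with $\gamma_\tau\ne0$, and the claim follows from \eqref{artin}.
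\end{proof}

The global input is the following proposition, proved in Section \ref{EK}. Its left side is defined by scaling into $N_p$ and passing to the limit over $S=o/p^n$. A divisor is viewed as a function on $K$ through $K/\fl\subset A(\CC)$; it is then supported on $p$-integral elements.

\begin{proposition}\label{global}
Suppose that $\Phi(\varepsilon y)\varepsilon^w=\Phi(y)$ for $\varepsilon\in\Gamma_0$. Let $D$ be an invariant degree zero divisor as above, with coefficients in $o\cap\Qb$. Then
\[
\big\langle\lk_D\delta_A(\Phi),[\Gamma_0]\big\rangle
=\pm\,\Omega_\Sigma^w\sum_{\lambda\in K^\times/\Gamma_0}D(\lambda)\Phi(-\lambda)\,\lambda^w\Nm(\lambda)^{-s}\Big|_{s=0}.
\]
The series has a continuation which is holomorphic at $s=0$, and both sides lie in $\Qb$.
\end{proposition}

\subsection{The interpolation formula}

\begin{proof}[Proof of Theorem \ref{main}]
Take $E$ large. The line $Ce_\sigma$ is defined over $E$, so $\exp(e_\sigma)$ has arbitrarily small nonzero multiples coming from $H(o_E(\chi))$. Proposition \ref{local}, applied modulo every $p^n$, gives
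\[
\z_\chi\Big(\bigwedge\exp(e_\sigma)\Big)=\pm\Big\langle\lk_{\chi(D)}\circ\,\delta_*\Big(\bigcup_{\p\in P}\mathbf b_\p\Big),[\Gamma]\Big\rangle .
\]

The group $\Gamma/\Gamma_0$ has finite index in $\mathcal U/o_p^\times=\Z^P$. Let $F\subset\mathcal U\cap o_p$ be the preimage of a set of coset representatives. Under Poincar\'e duality for $\Z^P$, the class $\bigcup\mathbf b_\p$ becomes $\pm1\in H_0(\Z^P,\Z[\Z^P])$, and restriction to $\Gamma/\Gamma_0$ becomes transfer. Hence
$(\bigcup\mathbf b_\p)\cap[\Gamma]=\pm[\Gamma_0]\otimes1_{t^{-1}F}$.
By Lemma \ref{compare} and Proposition \ref{global},
\begin{equation}\label{almost}
\z_\chi\Big(\bigwedge\exp(e_\sigma)\Big)=\pm\,\phi(-t)^{-1}\gamma^{-w}\,\Omega_\Sigma^w\sum_{\lambda\in(K\cap F)/\Gamma_0}\chi(D)(\lambda)\,\phi(\lambda)\lambda^w\Nm(\lambda)^{-s}\Big|_{s=0}.
\end{equation}

The divisor $x+A_0[\fa]$ corresponds to $1+\f(\fa\fb)^{-1}$. On this set $\phi(\lambda)\lambda^w=\chi((\lambda)^{(p)})$, by \eqref{artin}. The map $\lambda\mapsto(\lambda\fa\fb)^{(p)}$ is a bijection from $((1+\f(\fa\fb)^{-1})\cap F)/\Gamma_0$ onto the integral ideals prime to $p\f$ in the class of $\fa\fb$ in $\operatorname{Cl}$.

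On each coset in $F$, the norm of this ideal is a constant multiple of $\Nm(\lambda)$, and the sum over that coset is holomorphic at $0$ by Lemma \ref{kronecker} below. So $x+A_0[\fa]$ contributes $\chi(\fa\fb)^{-1}$ times the partial $L$-value of the class of $\fa\fb$. The same applies to $\fa\fc$. By \eqref{divisor}, the sum in \eqref{almost} is
\[
\chi(\fb)^{-1}\big(\Nm\fc-\chi(\fc)^{-1}\big)L_{p\f}(\chi,0).
\]
Finally $\phi(-t)=\chi(\kappa(-t))(-t)^{-w}$. The theorem follows with $u_\Sigma=([\fb]\kappa(-t))^{-1}$ and $\Omega_{p,\Sigma,\tau}=\gamma_\tau/\tau(-t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kummer}]
All $r_\p$ equal $1$, so one $A_0$ serves for both types. Let $A,A'$ be lifts of types $\Sigma,\Sigma'$. Define $D$ by \eqref{divisor}, but with $\fa$ running over the full ray class group modulo $\f$. Apply Proposition \ref{global} with $\Phi=1$. As in the last proof, $\langle\lk_{\chi(D)}\delta_A(1),[\Gamma_0]\rangle$ is a unit times $\mathcal L(\chi)$, and likewise for $\chi'$.

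We have $\chi(D)\equiv\chi'(D)\bmod\mathfrak m$, and $\lk$ is functorial for $o/p^n\to k$. It is therefore enough to show that $\delta_A(1)$ and $p^{|\Sigma\cap\Sigma'|}\delta_{A'}(1)$ lie in $N_p$ and agree modulo $\mathfrak m$ up to a unit. We do this one prime at a time.

Let $J_\p=\{\sigma,\bar\sigma\}$ with $\sigma\in\Sigma$. Then $\cA[\p^\infty]$ is a Lubin--Tate group for $\Q_{p^2}$. There are a coordinate $Y$ on it and an integral fiber coordinate $v$ on its universal vector extension such that, up to units,
\[
\ell_\sigma=Y+Y^{p^2}/p+\cdots,\qquad\ell_{\bar\sigma}=v+Y^p/p+Y^{p^3}/p^2+\cdots;
\]
see \cite[\S13]{GH}. The same holds for $A'$ with coordinates $Y',v'$, where $\sigma$ and $\bar\sigma$ are exchanged if $\sigma\notin\Sigma'$. The factor of $\delta_A(1)$ is the fraction $1/Y$, up to a unit.

Let $T$ be the reduction of $Y$. The reduction of $Y'$ is a uniformizer of $k[[T^{p^i}]]$, where $i$ is the height of the quasi-isogeny between the two formal groups. The action of $o_K$ on tangent spaces shows that $i$ is even exactly when $\sigma\in\Sigma'$. Tensoring $A'$ with $\p$ changes $i$ by $2$, so we may assume $i\in\{0,-1\}$.

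Note that $p+1\le p^2-1$, so the higher terms of the logarithms do not affect the fractions below. If $\sigma\notin\Sigma'$, then $i=-1$ and the factor of $\delta_{A'}(1)$ is $1/Y'^p$, up to a unit. If $\sigma\in\Sigma'$, then $i=0$ and $p$ times the factor is $(Y'^p+pv')/Y'^{p+1}$, up to a unit. In both cases the fraction is integral and reduces to a nonzero multiple of $1/T$.
\end{proof}

\section{A reciprocity law on $\Div^r$}\label{rec}

This section proves Proposition \ref{local}.

For every abelian v-sheaf $\mathcal E$ on $\Div^r$, fact (b) gives $\Gamma(\Div^r,\mathcal E)=\Gamma((\Div^1)^r,\mathcal E)^{S_r}$. Summation over $S_r$ is thus a natural transformation of left exact functors. Restriction to a slice topos is exact and preserves injectives, so we obtain
\[
\Tr:H^i((\Div^1)^r,m^*\mathcal E)\longrightarrow H^i(\Div^r,\mathcal E).
\]
This map is $S_r$-invariant and satisfies $\Tr m^*=r!$. It is natural in $\mathcal E$ and commutes with base change to $C$. For $c_i\in H^1(L,M)$ put
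\[
c=\Tr(c_1\boxtimes\dots\boxtimes c_r)\in H^r(\Div^r,M_r).
\]
This is multilinear and skew-symmetric in the $c_i$.

Pull $c$ back to $\cY$ and use $\Z_p\to\cO$. We get a class in $H^r(L^\times,R\Gamma(\cY,\cO)\otimes^{\mathbb L}M)$. Suppose that $M$ has finite cardinality. Since $p$ is invertible on $\cB$ and $\cX$, Mayer--Vietoris and Lemma \ref{cech} give
\[
R\Gamma(\cY,\cO)\otimes^{\mathbb L}M\cong R\Gamma(\cP,\cO)\otimes^{\mathbb L}M\longrightarrow(N[1/p]/N)[-r]\otimes^{\mathbb L}M=(N\otimes M)[1-r].
\]
We define $\rho_M(c_1,\dots,c_r)\in H^1(L^\times,N\otimes M)$ to be the image of $c$.

From now on $M=o_E(\chi)$ and the $c_i$ are as in the proposition. We first compute $c$ in characteristic zero.

\begin{lemma}\label{cycle}
The image of $c$ in $H^r(\Div^r_C,\cV_r)$ is the image of $\pm a\,\cl$.
\end{lemma}

\begin{proof}
By definition, $\exp(e_\sigma)$ is the cocycle $g\mapsto(g-1)f$, where $f$ is a section on $X-\infty$ with principal part $e_\sigma$. This is the boundary of $e_\sigma$ in equivariant cohomology. So the image of $\exp(e_\sigma)$ in $H^1(\Div^1_C,\cV_1)$ is that of $\pm\partial f_\sigma$.

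The preimage $m^{-1}(\infty_\Sigma)$ consists of the $r!$ permutations of $(\infty_{\sigma_1},\dots,\infty_{\sigma_r})$. Near this point, $m^*\log_{\sigma_i}=\prod_j\log_{\sigma_i}(x_j)$, and the factors with $j\ne i$ are invertible. Also $m^*\phi_\Sigma=\prod_i\phi_{\{\sigma_i\}}(x_i)$ there, since both sides are locally constant and equivariant and equal $1$ at $(t_{\sigma_i})_i$.

The map $\partial$ is linear over regular functions. Hence the component of $m^*\cl$ at this point is $\partial f_{\sigma_1}\boxtimes\dots\boxtimes\partial f_{\sigma_r}$. The other components are its translates under $S_r$. Applying $\Tr$ gives
$r!\,\cl=r!\Tr(\partial f_{\sigma_1}\boxtimes\dots\boxtimes\partial f_{\sigma_r})$, and we may divide by $r!$.
\end{proof}

Put $N'=(N[1/p]/N)(\chi)$. The Mayer--Vietoris boundary for $\cP=\cY\cup\cB$, followed by Lemma \ref{cech}, gives
\[
\Delta:H^r(L^\times,R\Gamma(\cX,\cO)(\chi))\longrightarrow H^1(L^\times,N').
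\]

\begin{lemma}\label{MV}
For $u\in C$ we have $\Delta(u\,\cl)=\pm(u\delta)_*\mathbf b$.
\end{lemma}

\begin{proof}
Let $\mathbf F$ be the integer-valued functions on $L^\times/o_L^\times=\Z$. Let $\mathbf F_+$ and $\mathbf F_-$ be those whose support is bounded below and above, respectively. In the exact sequence
\[
0\to\Z[L^\times/o_L^\times]\to\mathbf F_+\oplus\mathbf F_-\to\mathbf F\to0
\]
the boundary of the constant function $1$ is $\pm\mathbf b$.

View these as functions on $Z=L^\times t_\Sigma$. The support of an element of $\mathbf F_+$ accumulates only at the origin, so it is closed in $\cY$. The support of an element of $\mathbf F_-$ is closed in $Lt_\Sigma$, hence in $\cB$. Compute cohomology with the Godement resolution. Multiplication and extension by zero then map the sequence above, tensored with $R\Gamma_Z(\cX,\cO)$, equivariantly to the Mayer--Vietoris sequence of complexes.

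So $\Delta(u\,\cl)$ is the image of $\pm\mathbf b$ under the morphism $\Z[L^\times/o_L^\times]\to R\Gamma(\cP,\cO)(\chi)[r]\to N'$ given by multiplication with $u\,\cl$. This is a morphism between modules placed in degree zero, and by definition it is $u\delta$ modulo $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The square formed by $R\Gamma(\cP,\cO)\to R\Gamma(\cY,\cO)$ and its localization at $p$ is homotopy cartesian, and it maps to the Mayer--Vietoris square. Comparing the two boundary maps shows that
\[
p^{-n}:H^1(L^\times,N/p^n(\chi))\longrightarrow H^1(L^\times,N')
\]
takes the image of $\rho_{o_E/p^n}(c_1,\dots,c_r)$ to $\pm\Delta(p^{-n}c)$. By Lemmas \ref{cycle} and \ref{MV}, this equals $\pm(p^{-n}a\delta)_*\mathbf b$. It remains to see that the displayed map is injective. For this it suffices that $H^0(L^\times,N')=0$.

A nonzero invariant would give a nonzero $y\in N/p$ with $[p]^*y=\chi(p)y$. Let $N^{(j)}\subset N/p$ be spanned by the $T^a$ with $a\in p^j\Z^r$. It is the image of the local cohomology of $k[[T^{p^j}]]$, tensored with $o/p$. As $[p]$ factors through Frobenius, $[p]^*N^{(j)}\subset N^{(j+1)}$. Now $y$ lies in some $N^{(j)}$ and $\chi(p)$ is a unit, so $y$ lies in all of them. Hence $y=0$.
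\end{proof}

\section{Linking numbers and Eisenstein--Kronecker series}\label{EK}

This section proves Proposition \ref{global}. We use the following result, see \cite[Corollary 2.7]{Cole} and \cite[Th\'eor\`eme 2.4.1]{Lau}.

\begin{theorem}[Coleman, Laumon]\label{CL}
For an abelian variety $A$ in characteristic zero, $H^0(A^\natural,\cO)$ consists of the constants and $H^i(A^\natural,\cO)=0$ for $i>0$.
\end{theorem}

We begin over $\CC$. For a fractional ideal $\fl'$, the universal vector extension of $A=\CC^\Sigma/\fl'$ is $\CC^J/\fl'$. Let $z_1,\dots,z_g$ be the coordinates indexed by $\Sigma$, and $z'_1,\dots,z'_g$ those indexed by their conjugates. Write $z^w=z'^\beta z^{-\alpha}$, so that $\alpha_i\ge1$ and $\beta_i\ge0$. The smooth functions $v_i=z'_i-\bar z_i$ are periodic and vanish at torsion points. Let $\cF_b\subset\cF$ be the vector bundle of functions of degree at most $b$ along the fibers. Its smooth sections are polynomials in $v$.

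\begin{lemma}\label{kronecker}
Let $\Gamma_1\subset\Gamma_0$ have finite index, with $\varepsilon^w=1$ on $\Gamma_1$. For large $b$ there is an analytic equivariant class $\eta\in H^{g-1}_{\Gamma_1}(A-0,\cF_b)$ whose boundary is the fraction $z^w$, and such that
\[
\langle\eta(d),[\Gamma_1]\rangle=\pm\sum_{\lambda\in(d+\fl')/\Gamma_1}\lambda^w\Nm(\lambda)^{-s}\Big|_{s=0}
\]
for every nonzero torsion point $d$ fixed by $\Gamma_1$. The series continues holomorphically to $s=0$.
\end{lemma}

\begin{proof}
Let $\cH=\{h\in\mathbb R_{>0}^g:\prod h_i=1\}$, on which $\varepsilon$ acts by $h_i\mapsto|\varepsilon_i|^{-2}h_i$. This action is free and cocompact. Equivariant cohomology is computed by the invariant smooth forms on $(A-0)\times\cH$ in $d\bar z$ and $dh$, with differential $\nabla=\bar\partial+d_h$. Note that $\nabla v_i=-d\bar z_i$.

Choose a smooth $\psi\ge0$ that vanishes near $0$ and is positive on $[1/g,1]$. On $(\CC^g-0)\times\cH$ put
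\[
\mu_i=\frac{h_i|z_i|^2}{\sum_jh_j|z_j|^2},\qquad\psi_i=\frac{\psi(\mu_i)}{\sum_j\psi(\mu_j)},\qquad\theta=(g-1)!\,\nabla\psi_2\wedge\dots\wedge\nabla\psi_g.
\]
The $\psi_i$ form an invariant partition of unity for the cover $\{z_i\ne0\}$, and $\theta$ vanishes near the coordinate hyperplanes. So $z^w\theta$ is smooth, closed and invariant. Up to sign it is the Dolbeault representative of the \v Cech class $z^w$.

If all $z_i\ne0$, then $h\mapsto\mu$ is a diffeomorphism from $\cH$ onto the open simplex. The map $\mu\mapsto(\psi_i)$ preserves the faces of the simplex, so it has degree one. Thus $\int_{\{z\}\times\cH}\theta=\pm1$, with a sign independent of $z$.

Put $\nu=\prod|z_i|^2$, and let $\eta_s$ be the sum of the $\fl'$-translates of $\nu^{-s}z^w\theta$. It converges for $\operatorname{Re}s\gg0$. To continue it, let $f_s$ be smooth on $\CC^g-0$, entire in $s$, and homogeneous of degree $e-2gs$. Then $\sum_\lambda f_s(z+\lambda)$ continues meromorphically as a smooth function off $\fl'$. It has at most one pole. This pole is simple, and its residue is a constant multiple of the mean of $f_s$ on the unit sphere. Indeed, cut $f_s$ off near $0$ and apply Poisson summation. By integration by parts, the nonzero Fourier coefficients are entire and rapidly decreasing. The zeroth is computed in polar coordinates.

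Consider the coefficient of $v^{\beta'}d\bar z_I$ in $\nu^{-s}z^w\theta$, or in $\nu^{-s}\nabla\log\nu\wedge z^w\theta$. It is a form in $h$ whose coefficients are functions $f_s$ of the above kind. Here $\beta'\le\beta$, and under $\zeta\in(S^1)^g$ the coefficient transforms by $\zeta^{\beta'+1_I-\alpha-\beta}$. So its mean vanishes unless $I=\{1,\dots,g\}$, $\beta'=\beta$ and $\alpha=(1,\dots,1)$.

Since $\theta$ has degree $g-1$, it follows that $\eta_s$ is entire. The form $\nabla\eta_s$ is $-s$ times the sum of the translates of $\nu^{-s}\nabla\log\nu\wedge z^w\theta$. Therefore
\[
\nabla\eta_0=c\,v^\beta\,d\bar z_1\wedge\dots\wedge d\bar z_g,
\]
where $c=0$ unless $\alpha=(1,\dots,1)$. The coefficient $c$ does not depend on $h$, because the form is closed. Hence
\[
\eta=\eta_0+\frac{c}{\beta_1+1}\,v^\beta v_1\,d\bar z_2\wedge\dots\wedge d\bar z_g
\]
is closed. It is invariant, since for $\alpha=(1,\dots,1)$ the added term transforms by $\varepsilon^w\Nm(\varepsilon)=1$.

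Near $0$ the difference $\eta-z^w\theta$ is smooth. Local cohomology at a point vanishes below degree $g$, so the equivariant boundary of $\eta$ is determined by the ordinary one, and is $\pm z^w$. The added term vanishes at torsion points. For $\operatorname{Re}s\gg0$, unfolding the integral of $\eta_s$ over $\{d\}\times\cH/\Gamma_1$ gives $\pm\sum\lambda^w\Nm(\lambda)^{-s}$. Continue to $s=0$ and adjust the sign of $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
The class $\xi=\xi(\Phi)$ is $\Gamma_0$-invariant. Cohomology with support in $A[p^j]$ is concentrated in degree $g$, so $\xi$ is also an equivariant class. By Theorem \ref{CL},
\[
H^g_{\Gamma_0}(A,\cF)=H^g(\Gamma_0,\Qb)=0.
\]
Hence $\xi$ is the boundary of some $\eta\in H^{g-1}_{\Gamma_0}(A-A[p^j],\cF)$, unique up to $H^{g-1}(\Gamma_0,\Qb)$. For $d$ in the support of $D$, let $d_j$ be the torsion point of $A^\natural$ of order prime to $p$ with $p^jq(d_j)=d$. As $D$ has degree zero, the number
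\[
V=\sum_dD(d)\,\eta(d_j)\in H^{g-1}(\Gamma_0,\Qb)\cong\Qb
\]
does not depend on $\eta$. Here the sum denotes the equivariant evaluation map, and the isomorphism is given by $[\Gamma_0]$.

We first compute $V$ in $C$. Since $\Gamma_0$ is free abelian of finite rank, these cohomology groups commute with flat base change. After multiplying by a power of $p$ and enlarging $o'$, the class $\eta$ and the relation $\partial\eta=\xi$ extend to $\cA$. Pull them back by $\pr_j$, which takes the torsion point $d$ of $\widetilde A$ to $d_j$. By the definition of $\lk_D$, this shows that $V=\langle\lk_D\delta_A(\Phi),[\Gamma_0]\rangle$.

Now we compute $V$ in $\CC$. By GAGA and Theorem \ref{CL}, two analytic classes in $\cF_b$ with boundary $\xi$ differ by a constant class once $b$ is enlarged. So any such class computes $V$. Choose $\Gamma_1\subset\Gamma_0$ of finite index which fixes $A[p^j]$ and all the $d_j$, and on which $\varepsilon^w=1$. Restricting to $\Gamma_1$ multiplies both sides of the desired formula by $[\Gamma_0:\Gamma_1]$.

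Rescale the uniformization by $p^j$, so that $A(\CC)=\CC^\Sigma/p^j\fl$. The poles of $\xi$ are then the points $y\in\fl/p^j\fl$, with fractions $\Phi(y)\Omega_\Sigma^w(z-y)^w$. The point $d_j$ is represented by an element of $d+\fl$ lying in $p^jo_p$. Translate the class of Lemma \ref{kronecker}, for $\fl'=p^j\fl$, to each $y$ and sum. We get
\[
[\Gamma_0:\Gamma_1]\,V=\pm\,\Omega_\Sigma^w\sum_{d,\,y}D(d)\Phi(y)\sum_{\lambda\in(d_j-y+p^j\fl)/\Gamma_1}\lambda^w\Nm(\lambda)^{-s}\Big|_{s=0}.
\]
In the inner sum $\Phi(y)=\Phi(-\lambda)$, and the sets $d_j-y+p^j\fl$ partition $d+\fl$. This is the stated formula.
\end{proof}

\end{document}
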